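\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dens}[1]{\Big\langle\!\!\Big\langle #1\Big\rangle\!\!\Big\rangle}

\begin{document}

\title{Stationary non-equilibrium states and the Kolmogorov--Zakharov law
for lattice coagulation with mass-dependent diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study coagulation with a source of small clusters without making the mean
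field approximation. Clusters perform random walks on $\Z^d$, with a jump rate
that decays like $m^{-\mu}$ in the mass $m$, and merge when they meet. We prove
that in every dimension the system has a stationary state if and only if
$\mu<1$. For $d\ge2$ we show that, at large masses, every translation invariant
stationary state obeys the Kolmogorov--Zakharov law of the Smoluchowski
equation, with an explicit constant and with a logarithmic factor if $d=2$. For
$d=1$ we obtain matching upper and lower bounds with an exponent different from
the mean field one. The microscopic parameters are fixed throughout, and the
model has no known duality. The proof combines estimates for the history of a
typical monomer, a derivation of molecular chaos in the stationary state, and a
Liouville theorem for a coagulation--diffusion equation with a flux from zero
mass.
\end{abstract}

\tableofcontents

\section{Introduction}

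In aerosols, in colloids and on the surface of a growing crystal, small clusters
are supplied from outside, diffuse, and stick together. The usual description
assumes that the concentrations $n_k$ of clusters of mass $k$ solve
\begin{equation}\label{eq:smol}
\partial_tn_k=\frac12\sum_{l<k}K(k-l,l)n_{k-l}n_l-n_k\sum_{l\ge1}K(k,l)n_l+s_k ,
\end{equation}
where $s_k$ is the rate of injection. A stationary solution carries the mass flux
$J=\sum_kks_k$ to arbitrarily large sizes. If $K$ has homogeneity $\gamma$, one
expects $n_k\simeq c\sqrt J\,k^{-(3+\gamma)/2}$, where $c$ depends only on $K$. By
analogy with wave turbulence this is called the Kolmogorov--Zakharov law
\cite{CRZ04}.

Ferreira, Lukkarinen, Nota and Vel\'azquez \cite{FLNV} considered kernels
comparable to $x^{\gamma+\lambda}y^{-\lambda}+y^{\gamma+\lambda}x^{-\lambda}$. They
proved that \eqref{eq:smol} has a stationary solution if and only if
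$|\gamma+2\lambda|<1$, and that averages of such solutions are bounded above and
below by multiples of the power law. More general sources are treated in
\cite{Lau}.

Two questions lie behind these results. The first is whether a system of
particles has such a stationary state, given that \eqref{eq:smol} ignores
positions and correlations. The second is whether the large clusters follow the
power law itself, with the predicted constant. This is not automatic even for
\eqref{eq:smol}, because some homogeneous kernels have constant flux solutions
that are not power laws \cite{FLNV24}.

In this paper we address both questions for the basic model of diffusion limited
aggregation with deposition. Clusters are injected at every site of $\Z^d$. A
cluster of mass $m$ jumps to a random neighbouring site at rate
$D(m)\sim m^{-\mu}$, and it merges with any cluster that it finds there. Our main
result is the following. A stationary state exists if and only if $\mu<1$. In that
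case the mass $m_0$ at the origin satisfies, in every translation invariant
stationary state and as $R\to\infty$,
\begin{equation}\label{eq:main}
\begin{aligned}
\PP(m_0>R)&\asymp R^{-\frac{1-\mu}3},&&d=1,\\
\PP(m_0>R)&\sim\Big(\frac{(1+\mu)\cos(\pi\mu/2)}{2\pi^2}\,J\log R\Big)^{1/2}
R^{-\frac{1-\mu}2},&&d=2,\\
\PP(m_0>R)&\sim\Big(\frac{(1+\mu)\cos(\pi\mu/2)}{\pi(1-\mu)}\,JG_d\Big)^{1/2}
R^{-\frac{1-\mu}2},&&d\ge3.
\end{aligned}
\end{equation}
Here $G_d$ is the Green function of the simple random walk at the origin. For
$d\ge2$ we also prove that the density of large clusters, and the statistics of
their collisions, become deterministic and uniform in space and time.

The threshold $\mu=1$ and the exponents in \eqref{eq:main} were predicted by
Krapivsky, Mendes and Redner \cite{KMR98,KMR99} from rate equations and scaling
arguments. Simulations of a closely related model in $d=1$ are reported in
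\cite{CRZ08}. For constant $D$ the system is a version of the Takayasu model
\cite{TNT}. The positions of the clusters are then coalescing random walks, dual
to the voter model, and the methods of \cite{BG,BK} are available. We consider only
$\mu>0$, where the motion of a cluster depends on its whole history of collisions
and no duality or comparison principle is known.

We are not aware of earlier rigorous results on the stationary states in this
case. Coagulation--diffusion equations have been derived from particle systems in
\cite{LN,HR,YRH}, but on bounded time intervals and in a limit of vanishing
interaction range. These derivations do not reach the stationary state of a fixed
system. For a related model with mass-dependent rates, extended clusters and no
source, see \cite{BPS,BPSS}.

Several of our tools have precedents. The pigeonhole argument of
Section~\ref{sec:ex} goes back to Bramson and Griffeath \cite{BG}. The use of a
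pair functional to identify the collision rate follows Hammond and Rezakhanlou
\cite{HR}, and the use of the monotonicity of $D$ to bound correlations comes from
\cite{HR2,YRH}. Bounds of that type lose a power of the ratio of the largest to
the smallest diffusivity, which here is unbounded. We avoid the loss by applying
them only to monomers that have already reached a large cluster, and by showing
that the other monomers carry a negligible part of the flux. The limit of the
rescaled system is a priori a random solution of a coagulation--diffusion
equation, which could form patterns in space or oscillate in time. We exclude this
by an energy estimate for the derivative of its Laplace transform.

\subsection{On the choice of the rates}

As in \cite{KMR99}, clusters occupy a single site whatever their mass. The exponent
$\mu$ depends on the mechanism of transport. For instance, the Stokes--Einstein
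mobility of a compact droplet corresponds to $\mu=1/3$. For $d\ge3$ the effective
kernel turns out to be $(D(x)+D(y))/G_d$. It belongs to the class of \cite{FLNV}
with $\gamma=-\mu$ and $\lambda=\mu$, so the condition $\mu<1$ is exactly
$|\gamma+2\lambda|<1$. Kernels that also account for a growing collision radius,
such as the Brownian kernel, are not covered.

\subsection{Notations and plan of the paper}

We write $\Delta_1\phi(z)=\frac1{2d}\sum_{|e|=1}(\phi(z+e)-\phi(z))$ and
$|\nabla\phi|(z)=\max_{|e|=1}|\phi(z+e)-\phi(z)|$ for functions on $\Z^d$. Constants
$c,C$ may depend on the model and on test functions. They never depend on the mass
scale $R$ or on the choice of the stationary state. Spaces of Radon measures carry
the vague topology.

Section~\ref{sec:set} contains the definitions and the main results. Existence is
proved in Section~\ref{sec:ex} and nonexistence in Section~\ref{sec:nonex}. In
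Section~\ref{sec:est} we estimate the growth of a typical monomer and obtain
two-sided bounds in all dimensions. In Section~\ref{sec:conv} we derive the
continuous equation for $d\ge2$. In Section~\ref{sec:liou} we show that its only
stationary solution is the power law.

\section{Setting and main results}\label{sec:set}

We assume throughout that
\begin{equation}\label{eq:ass}
D:\N\to(0,\infty)\ \text{is non-increasing},\qquad
\lim_{m\to\infty}m^\mu D(m)=1\quad\text{for some }\mu>0,
\end{equation}
and that $(s_k)_{k\ge1}$ is non-negative, finitely supported and not zero. We put
$J=\sum_kks_k$, $D(0)=0$, and $D(R)=D(\lfloor R\rfloor)$ for real $R\ge1$.

\subsection{Scales and the constant flux solution}

Let $q_t(z)$ be the transition function of the random walk with generator
$\Delta_1$, and let $G(t)=\int_0^tq_r(0)\,dr$. The function $G$ is concave. As
$t\to\infty$ we have $G(t)\sim\sqrt{2t/\pi}$ if $d=1$, $G(t)\sim\pi^{-1}\log t$ if
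$d=2$, and $G(t)\to G_d<\infty$ if $d\ge3$.

The results can be guessed as follows. Let $\mu<1$. Suppose that the clusters with
mass of order $R$ have density $\rho$ and live for a time $T$, during which they
make $A=R^{-\mu}T$ steps. Each of them visits about $A/G(A)$ sites, so they meet if
$\rho A/G(A)\approx1$. They carry the flux $J$ if $R\rho\approx JT$. Accordingly,
for $R\ge1$ we define $A_R,T_R,\rho_R$ by
\begin{equation}\label{eq:scales}
A_R=R^{-\mu}T_R,\qquad \rho_R=G(A_R)/A_R,\qquad R\rho_R=JT_R .
\end{equation}
Equivalently, $A_R$ is the unique solution of $JA^2/G(A)=R^{1-\mu}$. With
\[
\sigma=\frac{1-\mu}2\in\Big(0,\frac12\Big)
\]
we find
\begin{equation}\label{eq:rho}
\rho_R\asymp R^{-2\sigma/3}\ \ (d=1),\qquad
\rho_R\sim\sqrt{\tfrac{\sigma}{\pi}J\log R}\;R^{-\sigma}\ \ (d=2),\qquad
\rho_R\sim\sqrt{JG_d}\,R^{-\sigma}\ \ (d\ge3).
\end{equation}
The functions $A_R$, $T_R$ and $1/\rho_R$ are increasing and regularly varying with
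positive indices, which for $d\ge2$ are $\sigma$, $1-\sigma$ and $\sigma$. In
particular, sums of $A_R$, $T_R$ or $\rho_R$ over dyadic values of $R$ are bounded
by a multiple of their largest term.

In these units the expected kernel for $d\ge2$, and its power law solution with
unit flux, are
\begin{equation}\label{eq:KZ}
K(x,y)=x^{-\mu}+y^{-\mu},\qquad f_*(dx)=c_\mu x^{-1-\sigma}dx,\qquad
c_\mu^2=\frac{\sigma(1-\sigma)\sin\pi\sigma}{\pi}.
\end{equation}

\subsection{Definition of stationary states and main results}

A configuration is $m=(m_z)\in\N_0^{\Z^d}$. At each site $z$ the mass increases by
$k$ at rate $s_k$. For each neighbour $z'$ of $z$, the pair $(m_z,m_{z'})$ is
replaced by $(0,m_z+m_{z'})$ at rate $D(m_z)/2d$. The rates are bounded and local,
so the usual construction from Poisson processes of injections and of jump attempts
defines a Feller process for all initial data.

\begin{definition}
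A stationary state is an invariant probability measure of this process on
$\N_0^{\Z^d}$. It is homogeneous if it is also invariant under translations.
\end{definition}

\begin{theorem}\label{thm:ex}
Let $d\ge1$ and $\mu<1$. If the initial law is translation invariant and has finite
mean mass per site, then $\sup_{t\ge0}\PP(m_0(t)>R)=O(\rho_R)$. The time averages of
the law are tight, and their limit points are homogeneous stationary states.
\end{theorem}

\begin{theorem}\label{thm:nonex}
Let $d\ge1$ and $\mu\ge1$. Then there is no stationary state, homogeneous or not.
\end{theorem}

\begin{theorem}\label{thm:bounds}
Let $d\ge1$ and $\mu<1$. Every homogeneous stationary state satisfies
$c\rho_R\le\PP(m_0>R)\le C\rho_R$ for all $R\ge1$.
\end{theorem}

For the sharp result, let $d\ge2$ and consider the stationary process, indexed by
$t\in\R$. Put $\ell=\sqrt{A_R}$ and $N=\rho_R\ell^d=G(A_R)A_R^{d/2-1}$. Note that
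$N\to\infty$ as $R\to\infty$. We define
\[
f^R_t=\frac1N\sum_{z:\,m_z(T_Rt)>0}\delta_{(z/\ell,\;m_z(T_Rt)/R)},\qquad
\mathbf f^R=dt\,f^R_t .
\]
The collision measure $\mathbf c^R$ has two atoms of weight $1/N$, at $(t,z,x,y)$ and
at $(t,z,y,x)$, for each merger of masses $Rx$ and $Ry$ at time $T_Rt$ and site
$\ell z$. An injection onto an occupied site counts as a merger.

\begin{theorem}\label{thm:KZ}
Let $d\ge2$ and $\mu<1$. As $R\to\infty$, uniformly over all homogeneous stationary
states,
\begin{equation}\label{eq:tail}
\frac{\PP(m_0>R)}{\rho_R}\longrightarrow\frac{c_\mu}{\sigma},
\end{equation}
and, in probability,
\[
\mathbf f^R\to dt\,dz\,f_*(dx),\qquad
\mathbf c^R\to dt\,dz\,K(x,y)f_*(dx)f_*(dy).
\]
\end{theorem}

\begin{remark}
The formulas \eqref{eq:main} follow from Theorems~\ref{thm:bounds} and~\ref{thm:KZ}
and from \eqref{eq:rho}. For $d\ge2$ the source enters the asymptotics only through
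$J$. Since the convergence is uniform, \eqref{eq:tail} also describes the long time
averages of the process started from the empty lattice.
\end{remark}

\begin{remark}
We do not prove that the stationary state is unique, we do not find the constant for
$d=1$, and we do not obtain asymptotics for the individual probabilities
$\PP(m_0=k)$.
\end{remark}

We will use the local central limit theorem and the standard bounds
$\sum_z|\nabla q_t|\le Ct^{-1/2}$ and $q_t(z)\le C_Lt^{-d/2}e^{-L|z|/\sqrt t}$, the
latter for $t\ge1$ and any $L$ (cf.\ \cite{LL}). Let $\pi_t(z)$ be the probability
that the walk started at $z$ visits $0$ by time $t$.

\begin{lemma}\label{lem:rw}
\emph{(i)} We have $\sum_z\pi_t(z)\le2t/G(t)$. If $r\ge1$ and $|z|_\infty\le r$, then
$\pi_{r^2}(z)\ge c\,r^{2-d}/G(r^2)$.

\emph{(ii)} There is $\kappa>0$ such that $t\mapsto t^\kappa q_t(z)$ is
non-decreasing for every $z$.
\end{lemma}

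\begin{proof}
Stopping at the first visit to $0$ gives
$\int_0^tq_r(z)dr\le\pi_t(z)G(t)\le\int_0^{2t}q_r(z)dr$. This and the local central
limit theorem prove (i). For (ii) we may take $d=1$, since the coordinates are
independent. Then $q_t(n)=e^{-t}I_{|n|}(t)$, and Poisson's integral for the Bessel
function gives, for $n\ge1$,
\[
\sqrt t\,q_t(n)=c_n\int_0^{2t}e^{-w}\big(w(2-w/t)\big)^{n-1/2}dw .
\]
This increases with $t$. For $n=0$, the formula
$q_t(0)=\pi^{-1}\int_0^\pi e^{-t(1-\cos\vartheta)}d\vartheta$ gives
$t|\partial_tq_t(0)|\le Cq_{t/2}(0)\le C'q_t(0)$.
\end{proof}

We regard a cluster of mass $m$ as a set of $m$ labelled monomers. Monomer $i$ is
born at time $t_i$ and site $o_i$. Its position is $Z_i(t)$, and its \emph{mass}
$M_i(t)$ is the mass of the cluster that contains it. It \emph{passes} $R$ at the
first time when $M_i>R$. Its \emph{clock} is $\int D(M_i)\,dt$. Two facts will be
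used repeatedly.

First, the $2d$ possible steps always have equal rates. Hence $Z_i$ is a rate one
simple random walk run with the clock of $i$. Likewise, from any given time until
$i$ and $j$ meet, $Z_i-Z_j$ is a simple random walk run with the sum of their
clocks. These walks are independent of the past, although not of the clocks.

Second, suppose that the law of the process is translation invariant, and that a
non-negative quantity is attached covariantly to monomers or to tuples of monomers.
Its \emph{density} is the expectation of its sum over the tuples assigned to the
origin. By the mass transport principle the density does not depend on whether we
assign a tuple to the birth site or to a later position of one of its members.

\section{Existence result}\label{sec:ex}

In this section $\mu<1$ and the law of the process is translation invariant. We
first show that a high density of clusters of comparable mass forces a large flux.
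We then compare this flux with $J$.

\begin{lemma}\label{lem:pig}
For $R,L\ge1$ there is $\theta\in(0,C_LT_R]$ with the following property. Let
$\mathcal S$ be a covariant set of monomers present at time $t$, determined by the
history up to $t$. Let $u$ be the density of monomers of $\mathcal S$ with mass in
$(R/2,R]$ at time $t$. Let $\Phi$ be the density of monomers of $\mathcal S$ that
pass $R$ during $(t,t+\theta]$. Then
\[
u\le T_R\Big(\frac JL+C_L\frac\Phi\theta\Big).
\]
\end{lemma}

\begin{proof}
Put $r=\lceil(L/\rho_R)^{1/d}\rceil$ and $\theta=r^2/D(R)$. The asymptotics of $G$
give $\rho_R^{-2/d}\le CA_R$. Hence $r^2\le C_LA_R$, $\theta\le C_LT_R$ and
$G(r^2)\le C_LG(A_R)$.

Consider the clusters with mass in $(R/2,R]$ at time $t$. Call one of them isolated
if there is no other within sup-distance $r$. A cube of side $r$ contains at most one
isolated cluster, so these clusters carry a density of monomers at most
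$Rr^{-d}\le JT_R/L$.

Let $i$ belong to a cluster that is not isolated, and let $j$ belong to another of
these clusters within distance $r$. If $M_i(t+\theta)\le R$, then $i$ and $j$ have
not met, although the clock of $i$ has advanced by at least $r^2$. By
Lemma~\ref{lem:rw}(i), $i$ therefore passes $R$ with conditional probability at least
$c\,r^{2-d}/G(r^2)$. Thus $u\le JT_R/L+Cr^{d-2}G(r^2)\Phi$. Finally,
\[
r^{d-2}G(r^2)=\frac{r^dG(r^2)}{\theta D(R)}
\le C_L\frac{G(A_R)R^\mu}{\rho_R\,\theta}=C_L\frac{T_R}\theta.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:U}
Let $U_R(t)=\E[m_0(t);\,m_0(t)\le R]$. Then $\sup_{t\ge0}U_R(t)\le CT_R+U_R(0)$. In a
homogeneous stationary state,
\begin{equation}\label{eq:upper}
\E[m_0;\,m_0\le R]\le CT_R,\qquad \E[m_0^{1-\mu};\,m_0\le R]\le CA_R,\qquad
\PP(m_0>R)\le C\rho_R .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi_R(t,t')$ be the density of monomers that pass $R$ during $(t,t']$.
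Conservation of mass reads
\[
U_R(t')+\Phi_R(t,t')=U_R(t)+J(t'-t).
\]
For each $R'=2^{-j}R\ge1$ apply Lemma~\ref{lem:pig} with $L=1$ to the set of all
monomers, and denote its two quantities by $u_{R'}(t)$ and $\Phi_{R'}(t,t+\theta)$.
Let $S=C_0T_R$, with $C_0$ so large that $S\ge\theta$ for all these $R'$. Since
$\Phi_{R'}$ is additive in time,
\[
\int_{t_1}^{t_1+S}u_{R'}(t)\,dt\le T_{R'}\big(JS+C\Phi_{R'}(t_1,t_1+2S)\big)
\le CT_{R'}\big(S+U_R(t_1)\big).
\]
We sum over $R'$, and use that $U_R(t_1+S)\le U_R(t)+JS$ for $t\in[t_1,t_1+S]$. This
gives
\[
U_R(t_1+S)\le JS+CT_R+\frac C{C_0}U_R(t_1).
\]
Fix $C_0\ge2C$. Iteration proves the first claim. In a stationary state $U_R$ is
constant and finite, so $U_R\le CT_R$. The other two bounds in \eqref{eq:upper}
follow by dyadic summation and \eqref{eq:scales}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex} (existence)]
We have $U_R(0)\le\E m_0(0)$ and $T_R\ge T_1>0$. Hence, uniformly in $t$,
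\[
\PP(m_0(t)>R)\le\sum_{j\ge1}\frac{2U_{2^jR}(t)}{2^jR}=O(\rho_R).
\]
So the laws of $m(t)$ are tight. By the Feller property, the limit points of their
time averages are invariant.
\end{proof}

\section{Nonexistence result}\label{sec:nonex}

If $\mu\ge1$, then $mD(m)$ is bounded. The jumps of the clusters then transport mass
at a bounded rate, and this is too slow to balance the source.

\begin{proof}[Proof of Theorem~\ref{thm:nonex} (nonexistence)]
Let $b_p(m)=1-e^{-pm}$, so that $b_p(m+m')=b_p(m)+b_p(m')-b_p(m)b_p(m')$. In a
stationary state the generator applied to $b_p(m_z)$ has mean zero:
\[
\E[e^{-pm_z}]\sum_ks_kb_p(k)+\Delta_1\E[D(m_\cdot)b_p(m_\cdot)](z)
=\frac1{2d}\sum_{|e|=1}\E[D(m_{z+e})b_p(m_{z+e})b_p(m_z)] .
\]
Divide by $p$ and let $p\to0$. Since $D(m)b_p(m)/p\le mD(m)\le C$ and all masses are
finite, dominated convergence gives $J+\Delta_1u=0$, where $u(z)=\E[m_zD(m_z)]$ is
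bounded. Summing over a cube of side $n$ we get $Jn^d\le Cn^{d-1}$, which is false for
large $n$.
\end{proof}

\section{Estimates for a typical monomer}\label{sec:est}

From now on $\mu<1$, and the process is homogeneous, stationary and indexed by
$t\in\R$. Every monomer has a finite age. Indeed, the cluster of a given monomer
receives injections at the constant rate $\sum_ks_k$. So the density of monomers that
are present at time $-a$ and have mass at most $R$ at time $0$ is at most $R$ times
the probability that a Poisson variable of mean $a\sum_ks_k$ is at most $R$. This
tends to zero as $a\to\infty$.

Let $\PP^\circ$ be the law of the history of a typical monomer. It is defined by
\[
J\,\E^\circ\Xi=\E\sum_{i:\,o_i=0,\ 0<t_i\le1}\Xi_i .
\]
We denote by $M(a)$ the mass of the typical monomer at age $a$, and by
$\mathcal A(a)$ its clock since birth. By stationarity and mass transport,
\[
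\E[m_0\psi(m_0)]=J\int_0^\infty\E^\circ\psi(M(a))\,da\qquad\text{for }\psi\ge0.
\]
Thus \eqref{eq:upper} yields
\begin{equation}\label{eq:tag}
\int_0^\infty\PP^\circ(M(a)\le R)\,da\le CT_R,\qquad
\E^\circ\mathcal A(T_R)\le CA_R .
\end{equation}
For the second bound we used that, once the monomer has passed $R$, its clock
advances by at most $T_RD(R)\le CA_R$ before age $T_R$.

By \eqref{eq:tag}, a monomer cannot grow too slowly. The next lemma shows that it
cannot grow too fast.

\begin{lemma}\label{lem:CS}
For all $R,R'\ge1$,
\[
\bar P:=\frac1{T_{R'}}\int_0^{T_{R'}}\PP^\circ(M(a)>R)\,da
\le C\Big(\frac{\PP(m_0>R)}{\rho_{R'}}\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
Write $A,T,\rho$ for the scales at $R'$, and let $L\ge1$. Let $n$ be the number of
monomers at the origin at time $0$ with age at most $T$ and clock at most $LA$. By
\eqref{eq:tag} there is $C_1\ge1$ such that
\[
\E[n;\,m_0>R]\ge JT(\bar P-C_1/L).
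\]
Next, $\E n^2$ is the density of ordered pairs of such monomers that lie in the same
cluster. Pairs injected together contribute at most $CJT$. Suppose instead that $j$
is born after $i$, at the site $z$. Given the past, the probability that they meet
before the sum of their clocks has advanced by $2LA$ is at most
$\pi_{2LA}(z-Z_i(t_j))$. Monomers are injected at rate $J$ at every site,
independently of the past. Using Lemma~\ref{lem:rw}(i) and $JT=R'\rho\ge\rho$, we
obtain
\[
\E n^2\le CJT+2(JT)^2\sum_z\pi_{2LA}(z)\le CL(JT)^2/\rho .
\]
The Cauchy--Schwarz inequality gives $(\bar P-C_1/L)_+^2\le CL\,\PP(m_0>R)/\rho$. Now
take $L=2C_1/\bar P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
The upper bound is in \eqref{eq:upper}. By \eqref{eq:tag},
$\bar P\ge1-CT_R/T_{R'}\ge1/2$ if $R'$ is a large fixed multiple of $R$.
Lemma~\ref{lem:CS} then gives $\PP(m_0>R)\ge c\rho_{R'}\ge c'\rho_R$.
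\end{proof}

\emph{In the rest of the paper $d\ge2$. We omit the index $R$ from $A,T,\rho$, and we
measure all times and ages in units of $T$.} Positions remain in $\Z^d$. We put
$X_i=M_i/R$ and $v_i=R^\mu D(M_i)$. Then monomer $i$ jumps at rate $Av_i$, and
monomers are injected at rate $JT=R\rho$ per site. By \eqref{eq:ass},
$v_i\le CX_i^{-\mu}$, and $v_iX_i^\mu\to1$ uniformly for $X_i$ bounded away from zero.

For the typical monomer, let $X(0-)$ be the rescaled mass of the injected cluster
that contains it, and let $\tau_x=\inf\{a\ge0:X(a)>x\}$. The stationary state is
allowed to depend on $R$. This will give the uniformity in Theorem~\ref{thm:KZ}.

\begin{lemma}\label{lem:tight}
\emph{(i)} For $a,x>0$,
\[
\limsup_{R\to\infty}\PP^\circ(X(a)\le x)\le C\,\frac{x^{1-\sigma}}a,\qquad
\limsup_{R\to\infty}\PP^\circ(X(a)>x)\le
C\Big(\frac a{x^{1-\sigma}}\Big)^{\frac\sigma{3(1-\sigma)}}.
\]
\emph{(ii)} $\limsup_{R\to\infty}\PP^\circ(\tau_x=\tau_y)$ tends to zero as $x/y\to0$.

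\noindent\emph{(iii)} For each $\Lambda\ge1$, the law of $\tau_\Lambda$ is uniformly
integrable with respect to $R$.
\end{lemma}

\begin{proof}
Recall that $X$ is non-decreasing. The first bound in (i) follows from
\eqref{eq:tag}. The second follows from Lemma~\ref{lem:CS} with $T_{R'}=2aT_R$, from
\eqref{eq:upper}, and from regular variation.

If $x<y$ and $\tau_x=\tau_y$, then for every $a$ either $X(a)\le x$ or $X(a)>y$.
Choosing $a=(xy)^{(1-\sigma)/2}$ in (i) proves (ii).

For (iii), apply Lemma~\ref{lem:pig} at each scale $R'=2^{-j}\Lambda R\ge1$ to the
monomers of age at least $a_0$. By stationarity and \eqref{eq:tag},
\[
\Phi/\theta\le J\,\PP^\circ(X(a_0)\le\Lambda)\le C_\Lambda/a_0 .
\]
Summing over $R'$ and dividing by $JT$, we get
\[
\E^\circ(\tau_\Lambda-a_0)_+\le C_\Lambda\big(L^{-1}+C_L/a_0\big).
\]
Let $a_0\to\infty$ and then $L\to\infty$.
\end{proof}

We deduce that the flux is carried by collisions of comparable clusters. Let
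$\bar c^R(dx,dy)$ be the intensity of $\mathbf c^R$ per unit of rescaled time and
volume. Counting each merger once for every monomer that takes part in it, we have
\begin{equation}\label{eq:palm}
\iint x\,\psi(x,y)\,\bar c^R(dx,dy)
=\E^\circ\sum_a\psi\big(X(a-),X(a)-X(a-)\big),
\end{equation}
where the sum is over the jumps of $X$. For $p>0$ put
$\Theta_p(x,y)=xe^{-px}(1-e^{-py})$.

\begin{lemma}\label{lem:local}
We have $\iint\Theta_p\,d\bar c^R\le1$ and
\[
\lim_{\eps\to0}\limsup_{R\to\infty}
\iint_{(x,y)\notin[\eps,1/\eps]^2}\Theta_p\,d\bar c^R=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:palm}, the integral of $\Theta_p$ is the expected total decrease of
$e^{-pX}$, which is at most $1$. The region $\{x+y>\Lambda\}$ contributes at most
\[
\E^\circ e^{-pX(\tau_\Lambda-)}\le e^{-p\sqrt\Lambda}
+\PP^\circ(\tau_{\sqrt\Lambda}=\tau_\Lambda).
\]
The region $\{x\le\eps\}$ contributes at most
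\[
\E^\circ[1-e^{-pX(\tau_\eps)}]\le p\sqrt\eps+\PP^\circ(\tau_\eps=\tau_{\sqrt\eps}).
\]
On $\{x+y\le\Lambda\}$ we have $\Theta_p(x,y)\le C_\Lambda\Theta_p(y,x)$. Since
$\bar c^R$ is symmetric, the last bound also controls the region
$\{y\le\eps,\ x+y\le\Lambda\}$. We conclude by Lemma~\ref{lem:tight}(ii), letting
$\eps\to0$ and then $\Lambda\to\infty$.
\end{proof}

\section{Convergence of the lattice model to the continuous model}\label{sec:conv}

We begin by describing the possible limits. For a measure $f$ on $(0,\infty)$ we use
the Laplace transforms (cf.\ \cite{MP})
\[
B(p)=\int(1-e^{-px})f(dx),\qquad F(p)=\int(1-e^{-px})x^{-\mu}f(dx).
\]
Primes denote derivatives in $p$. Note that $\iint\Theta_pK\,df\,df=(BF)'(p)$.

\begin{definition}\label{def:field}
A stationary flux field is a measurable random field $f(t,z,\cdot)$,
$(t,z)\in\R^{1+d}$, of Radon measures on $(0,\infty)$ with the following properties.
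Its law is invariant under translations of $\R^{1+d}$, and
$\E f((x,\infty))\le Cx^{-\sigma}$ for all $x>0$. For every $p>0$ we have
$\E(BF)'(p)<\infty$ and, almost surely in the sense of distributions,
\begin{equation}\label{eq:pde}
\partial_tB'=\frac1{2d}\Delta_zF'+1-(BF)' .
\end{equation}
\end{definition}

This is the Smoluchowski equation with kernel $K$, diffusivity $x^{-\mu}/2d$ and a
unit flux of mass entering at $x=0$. The goal of this section is the following result.

\begin{theorem}\label{thm:limit}
The laws of $(\mathbf f^R,\mathbf c^R)$ are tight as $R\to\infty$. Every limit point has
the form
\[
\mathbf f=dt\,dz\,f(t,z,dx),\qquad \mathbf c=dt\,dz\,K(x,y)f(t,z,dx)f(t,z,dy),
\]
where $f$ is a stationary flux field. Moreover, the integrals of $\mathbf f^R$ against
a compactly supported test function are uniformly integrable.
\end{theorem}

\subsection{Active monomers and correlation bounds}

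Let $0<\delta<1/2$. A monomer is \emph{good} if at age $\delta$ it satisfies
$X_i\ge\delta^3$ and $|Z_i-o_i|\le\ell/\delta$. It is \emph{active} at time $t$ if it is
good and $t\in I_i:=[t_i+2\delta,t_i+1/\delta]$. For a cluster of rescaled mass $x$ we
write $x=\hat x+\check x$, where $\hat x$ is $1/R$ times the number of its active
monomers.

\begin{lemma}\label{lem:inactive}
For every $\Lambda\ge1$,
\[
\lim_{\delta\to0}\limsup_{R\to\infty}\E^\circ\int_{[0,\tau_\Lambda)}
\one\{\text{not active at age }a\}\,\big(da+dX(a)\big)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tag}, the mean square displacement at age $\delta$ is at most $C\ell^2$.
Together with Lemma~\ref{lem:tight}(i) this gives
$\limsup_R\PP^\circ(\text{not good})\le C\delta^{1/2}$. The integral is at most
\[
2\delta+(\tau_\Lambda-1/\delta)_++\min(X(2\delta),\Lambda)
+\Lambda\one\{\tau_\Lambda>1/\delta\}+(\tau_\Lambda+\Lambda)\one\{\text{not good}\}.
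\]
Each term is controlled by Lemma~\ref{lem:tight}(i) and (iii).
\end{proof}

Fix $\Lambda\ge1$ and $t_0>0$. Let $\zeta_i(t)$ be the indicator that $i$ is active and
$X_i(t)\le\Lambda$. For a tuple $\mathbf i=(i_1,\dots,i_k)$, let $\zeta_{\mathbf i}(t)$ be
$\prod_l\zeta_{i_l}(t)$ times the indicator that the $k$ monomers lie in distinct
clusters. Constants $C_*$ may depend on $\delta,\Lambda,t_0$ and $k$, and $R$ is taken
large enough.

Let $\Pi$ be the whole injection process. We include $\sigma(\Pi)$ in the filtration at
all times. This does not change the law of the future jump attempts.

\begin{lemma}\label{lem:corr}
Assign to each $k$-tuple a time $t_{\mathbf i}$ that depends only on $\Pi$. Then for all
sites $z_1,\dots,z_k$,
\[
\E\sum_{\mathbf i:\,|t_{\mathbf i}|\le t_0}\zeta_{\mathbf i}(t_{\mathbf i})
\prod_{l=1}^k\one\{Z_{i_l}(t_{\mathbf i})=z_l\}\le C_*(R\rho)^k .
\]
\end{lemma}

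\begin{proof}
Condition on $\Pi$. Fix a tuple such that $t=t_{\mathbf i}$ lies in all the intervals
$I_{i_l}$. The function $\chi(r,z,v)=v^\kappa q_{Avr}(z)$ solves
$\partial_r\chi=Av\Delta_1\chi$, and it is non-decreasing in $v$ by
Lemma~\ref{lem:rw}(ii). For $i=i_l$ and $t_i+\delta\le t'\le t$ put
\[
Y_l(t')=\one\{i\text{ good}\}\,\chi\big(t-t',Z_i(t')-z_l,v_i(t')\big).
\]
At the time $t'=t_i+\delta$ a good monomer has $v_i\le C\delta^{-3\mu}$ and
$|Z_i-o_i|\le\ell/\delta$, and $t-t'\in[\delta,1/\delta]$. By the monotonicity in $v$ and
the bound on $q$,
\[
Y_l(t_i+\delta)\le\bar Y_l:=C_*\ell^{-d}e^{-|z_l-o_i|/\ell}.
\]
We set $Y_l(t')=\bar Y_l$ for $t'<t_i+\delta$.

Since $v_i$ only decreases, $Y_l$ is the sum of a non-increasing process and a martingale
driven by the jumps of $Z_i$. Monomers in distinct clusters never jump simultaneously.
Hence $\prod_lY_l(t')$, multiplied by the indicator that no two of the monomers have met
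by time $t'$, is a supermartingale. If $\zeta_i(t)=1$ and $Z_i(t)=z_l$, then
$Y_l(t)=v_i(t)^\kappa\ge1/C_*$. So the conditional expectation of the summand is at most
$C_*\prod_l\bar Y_l$.

The monomers that contribute come from distinct injections, in a time interval of length
at most $2t_0+1/\delta$. Their intensity is $R\rho$ per site and unit time, and
$\sum_o\ell^{-d}e^{-|o|/\ell}\le C$. The formula for the factorial moments of a Poisson
process finishes the proof.
\end{proof}

For a quantity $\Xi$ attached to $k$-tuples, let $\langle\!\langle\Xi\rangle\!\rangle$ be
its density divided by $R^k\rho$. Lemma~\ref{lem:corr} gives, for $\psi\ge0$,
\begin{equation}\label{eq:corr}
\dens{\one\{|t_{\mathbf i}|\le t_0\}\,
\big[\zeta_{\mathbf i}\,\psi(Z_{i_1}-Z_{i_2},\dots,Z_{i_1}-Z_{i_k})\big](t_{\mathbf i})}
\le C_*\rho^{k-1}\sum\psi .
\end{equation}

\subsection{Molecular chaos}

For $0<\eta<1$ we define the following functions on $\Z^d$:
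\[
h=\frac1{G(\eta A)}\int_0^{\eta A}q_r\,dr,\qquad g=\frac{A\,q_{\eta A}}{G(\eta A)} .
\]
Then $0\le h\le h(0)=1$, and $A\Delta_1h=g$ away from the origin. Since $d\ge2$, we have
$G(\eta A)/G(A)\to1$. Recalling that $\rho=G(A)/A$, we get for large $R$
\begin{equation}\label{eq:h}
\rho\sum g\le2,\qquad\rho\sum h\le2\eta,\qquad
\rho\sum|\nabla h|\le\frac{C\sqrt\eta}\ell,\qquad
\rho\sum|\nabla h|^2\le\frac C{\ell^2}.
\end{equation}
The last bound follows from $-\sum h\Delta_1h\le1/G(\eta A)$. The constants $C_*$ do not
depend on $\eta$. We write $h_{ij}=h(Z_i-Z_j)$, and similarly $g_{ij}$ and
$|\nabla h|_{ij}$. All processes are right continuous.

The next lemma says that a cluster rarely changes its mass while two others are close
to it, or merges with one while another is close.

\begin{lemma}\label{lem:three}
On the interval $I_i\cap I_j\cap I_k$, the process
$\xi_{ijk}=\zeta_{ijk}(\Lambda+1-X_i)$ is non-increasing, and
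\[
\dens{\int_{I_i\cap I_j\cap I_k\cap[-t_0,t_0]}h_{ij}(t)h_{ik}(t)\,(-d\xi_{ijk}(t))}
\le C_*\eta .
\]
\end{lemma}

\begin{proof}
Monotonicity is clear. For $H=h_{ij}h_{ik}$ we have
$d(\xi_{ijk}H)=\xi_{ijk}(t-)\,dH+H(t)\,d\xi_{ijk}$. While $\xi_{ijk}>0$, the three
monomers jump separately at rates at most $C_*A$. The drift of $H$ is then bounded by
\[
C_*\big(g_{ij}h_{ik}+h_{ij}g_{ik}+A|\nabla h|_{ij}|\nabla h|_{ik}\big).
\]
By \eqref{eq:corr} and \eqref{eq:h}, the drift contributes at most $C_*\eta$. The value of
$\xi_{ijk}H$ at the left end of the interval contributes at most $C_*\eta^2$, because that
time depends only on $\Pi$. The value at the right end is non-negative, and the martingale
has mean zero.
\end{proof}

Fix non-negative test functions $\phi\in C_c^\infty(\R^{1+d})$ and
$\psi_1,\psi_2\in C_c^\infty(0,\infty)$, and put $\Psi(x,y)=x\psi_1(x)\,y\psi_2(y)$. Let
$Q_\eta$ be the centred Gaussian density with covariance $\eta I/d$. We define
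\begin{align*}
f^{R,\delta}_t&=\frac1{RN}\sum_{i\text{ active}}\frac1{X_i}\,\delta_{(Z_i/\ell,X_i)}
\ \le\ f^R_t,\\
\mathcal Q_\eta(f)&=\int dt\iint\phi(t,z)Q_\eta(z-z')K(x,y)\Psi(x,y)\,
f_t(dz,dx)f_t(dz',dy).
\end{align*}

\begin{proposition}\label{prop:chaos}
For all large $\Lambda$,
\[
\limsup_{R\to\infty}\E\big|\langle\mathbf c^R,\phi\Psi\rangle
-\mathcal Q_\eta(f^{R,\delta})\big|\le C_*\sqrt\eta+\omega(\delta,\Lambda),
\]
where $\omega$ does not depend on $\eta$ and
$\lim_{\Lambda\to\infty}\limsup_{\delta\to0}\omega(\delta,\Lambda)=0$.
\end{proposition}

\begin{proof}
Choose $\Lambda_0\ge1$ such that $\psi_1,\psi_2$ vanish on $[\Lambda_0,\infty)$, and let
$\Lambda>\Lambda_0$. Choose $t_0$ and a cube $\mathcal B\subset\Z^d$ of side $C\ell$ such
that $\phi(t,\cdot/\ell)$ vanishes unless $|t|<t_0$, and is supported at distance more
than one from the complement of $\mathcal B$. On $I_i\cap I_j$ put
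\[
\xi_{ij}=\zeta_{ij}\,\psi_1(X_i)\psi_2(X_j),\qquad P_{ij}=\phi(t,Z_i/\ell)\,h_{ij}.
\]
We integrate the identity
\[
d(\xi_{ij}P_{ij})=\xi_{ij}(t-)\,dP_{ij}+P_{ij}(t)\,d\xi_{ij}
\]
over $I_i\cap I_j$, sum over ordered pairs, and divide by $R^2N$. There are five kinds of
terms.

\emph{1. Boundary terms.} By \eqref{eq:corr} and \eqref{eq:h}, their $L^1$ norm is at most
$C_*\eta$.

\emph{2. The drift.} While $\xi_{ij}\ne0$, the drift of $P_{ij}$ is
\[
\phi(t,Z_i/\ell)(v_i+v_j)g_{ij}
+O\big(C_*(h_{ij}+\ell|\nabla h|_{ij})\one_{\mathcal B}(Z_i)\big).
\]
The remainder contributes at most $C_*\sqrt\eta$ in $L^1$. By the local central limit
theorem and the exponential bound on $q$,
\[
Ng(z)=Q_\eta(z/\ell)+o(1)e^{-|z|/\ell}
\]
uniformly in $z$. Also $v_i+v_j=K(X_i,X_j)+o(1)$. So, by \eqref{eq:corr}, the main term is
$\mathcal Q_\eta(f^{R,\delta})+o(1)$ in $L^1$. Here we used that the diagonal $z=z'$
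contributes $O(1/N)$ to $\mathcal Q_\eta$.

\emph{3. The martingale.} Let $n_z=R^{-1}\sum_i\zeta_i\one\{Z_i=z\}\le\Lambda$ and
$h^\sharp=|\nabla h|+h/\ell$. If $n_z>0$, the cluster at $z$ jumps at rate at most $C_*A$.
Such a jump changes the martingale by at most
\[
\frac CN\,n_z\sum_{z'\ne z}n_{z'}h^\sharp(z-z')
\big(\one_{\mathcal B}(z)+\one_{\mathcal B}(z')\big).
\]
By Lemma~\ref{lem:corr} with $k=2,3$ and by \eqref{eq:h}, the variance is at most
\[
\frac{C_*A\,\ell^d\rho}{N^2}
\Big(\rho\sum(h^\sharp)^2+\big(\rho\sum h^\sharp\big)^2\Big)\le\frac{C_*}N\to0 .
\]

\emph{4. Mergers of $i$ with $j$.} At such a time $h_{ij}=1$ and $\xi_{ij}$ drops to zero.
The sum of these terms is $-\langle\mathbf c^R,\phi\Psi\rangle$, except that in each atom
$xy$ is replaced by $\hat x\hat y$. Note that $0\le xy-\hat x\hat y\le\check xy+x\check y$.
As in \eqref{eq:palm}, the intensity of the sum of $\check xy$ over the mergers with
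$x+y\le2\Lambda$ equals
\[
\omega_1=\E^\circ\int_{[0,\tau_{2\Lambda})}\one\{\text{not active at age }a\}\,dX(a).
\]
So the error is at most $C\omega_1$ in $L^1$.

\emph{5. Mergers with a third cluster.} By symmetry it is enough to consider the times when
the cluster of $i$, of mass $x$, merges with a cluster of mass $y$ that does not contain
$j$. Then $\xi_{ij}$ changes by at most $C\min(y,1)$. It changes only if $i$ and $j$ are
active and $x,X_j\le\Lambda_0$. Hence the $L^1$ norm of these terms is at most
\begin{equation}\label{eq:third}
C\dens{\sum_{|t|\le t_0}\min(y,1)\,Y_i(t)},\qquad Y_i=\frac1R\sum_jh_{ij}.
\end{equation}
The first sum is over the mergers at which $i$ is active and $x\le\Lambda_0$. The second is
over the active $j$ with $X_j\le\Lambda_0$ that lie outside the merged cluster.

Let $Y_i^{(2)}=R^{-2}\sum h_{ij}h_{ik}$, summed over the pairs $j,k$ of such monomers that
lie in distinct clusters. Each cluster contributes at most $\Lambda_0$ to $Y_i$. Thus
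$Y_i^2\le\Lambda_0Y_i+Y_i^{(2)}$, and so $Y_i\le\Lambda_0+Y_i^{(2)}$. Next,
\[
\min(y,1)\le\hat y\one_{y\le\Lambda}+r,\qquad
r:=\min(\check y,1)\one_{y\le\Lambda}+\one_{y>\Lambda}\le\min(y,1).
\]
Combining these inequalities,
\[
\min(y,1)Y_i\le\hat y\one_{y\le\Lambda}Y_i+\min(y,1)Y_i^{(2)}
+\Lambda_0\big(\check y\one_{y\le\Lambda}+\one_{y>\Lambda}\big).
\]
In the first term write $\hat y=R^{-1}\sum_k1$, where $k$ runs over the active monomers of
the third cluster. For these $k$ we have $h_{ik}(t)=1$, and $\xi_{ijk}$ drops by at least
$1$. For the pairs $j,k$ in the second term, $\xi_{ijk}$ drops by at least $\min(y,1)$. By
Lemma~\ref{lem:three}, these two terms contribute at most $C_*\eta$ to \eqref{eq:third}.
Summing the last term over the monomers $i$ of the first cluster, we see that it
contributes at most $C\omega_1+C\,\PP^\circ(\tau_{\Lambda_0}=\tau_\Lambda)$.

The proposition follows with
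$\omega=C\limsup_R\big(\omega_1+\PP^\circ(\tau_{\Lambda_0}=\tau_\Lambda)\big)$, by
Lemmas~\ref{lem:inactive} and~\ref{lem:tight}(ii). Here $C$ depends on neither $\delta$
nor $\Lambda$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By \eqref{eq:upper} and Lemma~\ref{lem:local}, the intensities of $\mathbf f^R$ and
$\mathbf c^R$ are locally bounded. This gives tightness. We pass to a subsequence along
which $\mathbf f^R$, $\mathbf c^R$ and all $\mathbf f^{R,\delta}=dt\,f_t^{R,\delta}$,
$\delta=1/3,1/4,\dots$, converge jointly in law to $\mathbf f$, $\mathbf c$ and
$\mathbf f^\delta\le\mathbf f$. The limit is invariant under translations of $\R^{1+d}$.

\emph{Densities.} Let $\varphi\in C_c^\infty(\R^d)$ and $\psi\in C_c^\infty(0,\infty)$, and
put
\[
S(t)=\langle f_t^{R,\delta},\varphi(z)\,x\psi(x)\rangle
=\frac1{RN}\sum_{i\text{ active}}\varphi(Z_i/\ell)\psi(X_i).
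\]
By Lemma~\ref{lem:corr}, $S(t)$ is bounded in $L^3$ and
$\E S(t)^2\le C_*\|\varphi\|_{L^1}^2+o(1)$, with $C_*$ independent of $\varphi$. It follows
that $\mathbf f^\delta=dt\,dz\,f^\delta(t,z,dx)$, where $f^\delta(t,z,\cdot)$ gives square
integrable mass to compact sets.

By Lemma~\ref{lem:inactive}, the intensity of $\mathbf f^R-\mathbf f^{R,\delta}$ on compact
sets tends to zero as $R\to\infty$ and then $\delta\to0$. This proves the uniform
integrability. It also shows that $\mathbf f=dt\,dz\,f(t,z,dx)$, and that $f^\delta\to f$
in $L^1$ on compact sets. We take the stationary versions of these densities obtained by
differentiation along shrinking cubes. The bound $\E f((x,\infty))\le Cx^{-\sigma}$ follows
from \eqref{eq:upper}.

\emph{The collision measure.} We claim that $\E|S(t+r)-S(t)|\le C_*\sqrt r$ for
$0<r\le1$. By mass transport it suffices to integrate, over the age $a$, the expected
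change of the summand of a typical monomer between the ages $a$ and $a+r$. Its activity
changes for a set of ages of measure at most $2r$. While it is active, its mean
displacement is at most $C_*\ell\sqrt r$. Since $X$ is monotone,
\[
\int_0^\infty|\psi(X(a+r))-\psi(X(a))|\,da\le r\|\psi'\|_{L^1}.
\]
This proves the claim. Together with the $L^3$ bound, it shows that mollifying $S$ in time
changes it by a quantity that is small in $L^2$, uniformly in $R$.

By Lemma~\ref{lem:corr}, $\mathcal Q_\eta(f^{R,\delta})$ can be approximated in $L^1$,
uniformly in $R$, by finite sums of integrals $\int\chi(t)S_1(t)S_2(t)\,dt$, with $S_1,S_2$
of the above form and $\chi\in C_c(\R)$. After mollification in time these are continuous
functions of $\mathbf f^{R,\delta}$. Therefore $\mathcal Q_\eta(f^{R,\delta})$ converges in
law to $\mathcal Q_\eta(f^\delta)$, jointly with the other variables. By Fatou's lemma and
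Proposition~\ref{prop:chaos},
\[
\E|\langle\mathbf c,\phi\Psi\rangle-\mathcal Q_\eta(f^\delta)|
\le C_*\sqrt\eta+\omega(\delta,\Lambda).
\]
Since $f^\delta$ is square integrable, $\mathcal Q_\eta(f^\delta)$ converges in $L^1$, as
$\eta\to0$, to
\[
\mathcal Q_0(f^\delta)=\int\phi\iint K\Psi\,df^\delta df^\delta\,dt\,dz .
\]
Letting $\delta\to0$ and then $\Lambda\to\infty$, we see that
$\mathcal Q_0(f^\delta)\to\langle\mathbf c,\phi\Psi\rangle$ in $L^1$. On the other hand,
$f^\delta\le f$, and $f^\delta\to f$ almost everywhere along a subsequence. By Fatou's lemma,
$\mathcal Q_0(f^\delta)\to\mathcal Q_0(f)$ along this subsequence. This identifies
$\mathbf c$.

\emph{The equation.} We integrate the differential of $\phi(t,Z_i/\ell)e^{-pX_i}$ over the
life of monomer $i$, sum over $i$, and divide by $RN$. The sum of the initial values tends
to $\int\phi$, by the law of large numbers for $\Pi$. The jumps of the masses give
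$-\langle\mathbf c^R,\phi\Theta_p\rangle$. The martingale has variance at most
\[
CN^{-2}\ell^d\,\E[(m_0/R)^{2-\mu}e^{-2pm_0/R}]\le C/N,
\]
by \eqref{eq:upper}. Hence, in probability,
\[
\Big\langle\mathbf f^R,\Big(\partial_t\phi+\frac{R^\mu D(Rx)}{2d}\Delta\phi\Big)
xe^{-px}\Big\rangle+\int\phi-\langle\mathbf c^R,\phi\Theta_p\rangle\to0 .
\]
By \eqref{eq:upper}, the masses $x\notin[\eps,1/\eps]$ contribute at most
$C(A_{\eps R}/A_R+\rho_{R/\eps}/\rho_R)$ in mean to the first term. This tends to
$C\eps^\sigma$. The corresponding part of the last term is controlled by
Lemma~\ref{lem:local}. So we may pass to the limit, and we obtain \eqref{eq:pde} together
with $\E(BF)'\le1$.
\end{proof}

\section{A Liouville theorem for the continuous model}\label{sec:liou}

\begin{theorem}\label{thm:liou}
Let $0<\mu<1$. Every stationary flux field is almost surely equal to $f_*$.
\end{theorem}

Let $B_*,F_*$ be the transforms of $f_*$. Since $\sigma+\mu=1-\sigma$, we have
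\[
B_*(p)=c_\mu\frac{\Gamma(1-\sigma)}\sigma\,p^\sigma,\qquad
F_*(p)=c_\mu\frac{\Gamma(\sigma)}{1-\sigma}\,p^{1-\sigma},\qquad B_*F_*=p .
\]
The idea of the proof is to multiply \eqref{eq:pde} by $(B-B_*)'p^{-\sigma}$, integrate in
$p$, and take expectations. The time derivative disappears. The diffusion gives a
non-negative term. The coagulation gives a cubic term, which is non-negative by the
concavity of $F$, and a quadratic term, which has a positive Mellin symbol. The integrals
are scale invariant, so we will have to multiply $p^{-\sigma}$ by a slowly varying cut-off.

\begin{proof}
All fields are evaluated at $(t,z)=0$, and $\|\cdot\|$ is the norm of $L^2(\PP)$. We put
$W=(BF)'\ge0$ and
\[
\mathcal I\psi(p_0)=\frac1{\Gamma(\mu)}\int_{p_0}^\infty(p-p_0)^{\mu-1}\psi(p)\,dp .
\]
Note that $\mathcal IB'=F'$.

\emph{Step 1: second moments.} Taking expectations in \eqref{eq:pde} gives $\E W=1$. Since
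$B$ and $F$ vanish at $p=0$, it follows that $\E[BF]=p$. Now
$BF\ge c\,p^\mu f([1/p,2/p])^2$, so that $\|f([x,2x])\|\le Cx^{-\sigma}$. By dyadic
summation,
\begin{equation}\label{eq:L2}
\|B\|+p\|B'\|+p^2\|B''\|\le Cp^\sigma,\qquad \|F\|+p\|F'\|\le Cp^{1-\sigma}.
\end{equation}

\emph{Step 2: the energy inequality.} Let the index $n$ denote convolution in $(t,z)$ with a
smooth, non-negative, compactly supported approximate identity. We mollify \eqref{eq:pde}
and multiply by $B_n'$. By stationarity and \eqref{eq:L2}, for every $p$,
\begin{equation}\label{eq:en}
\E[B_n'W_n]-\E B'=-\frac1{2d}\,\E[\nabla_zB_n'\cdot\nabla_zF_n'] .
\end{equation}
Let $\nu=e^{-p_0x}x^{1-\mu}\partial_{z_l}f_n$. By Step 1 this is a signed measure with square
integrable total variation. We have
\[
\mathcal I(\partial_{z_l}B_n'\,\partial_{z_l}F_n')(p_0)
=\frac12\iint\frac{x^\mu+y^\mu}{(x+y)^\mu}\,\nu(dx)\nu(dy)\ge0 .
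\]
Indeed, the kernel is bounded and equals
\[
1+\frac{\mu}{\Gamma(1-\mu)}(x+y)^{-\mu}\int_0^\infty(1-e^{-rx})(1-e^{-ry})r^{-1-\mu}dr ,
\]
and $(x+y)^{-\mu}$ is positive definite. (This is a form of the inequality for fractional
derivatives in \cite{Ali}.)

We apply $\mathcal I$ to \eqref{eq:en} and let $n\to\infty$. Since $B_n'W_n\ge0$, Fatou's
lemma gives
\begin{equation}\label{eq:en2}
\mathcal I\big(\E[B'W]\big)(p_0)\le\mathcal I(\E B')(p_0)\qquad\text{for all }p_0>0 .
\end{equation}

\emph{Step 3: the weight.} Let $0<\eps<\sigma/2$. We integrate \eqref{eq:en2} against
$p_0^{\sigma-1}e^{-\eps|\log p_0|}dp_0$. The result is
\[
\int w\,\E[B'W]\,dp\le\int w\,\E B'\,dp,
\]
where $w(p)=p^{-\sigma}\varpi(\log p)^2$ and
\[
\varpi(y)^2=\frac1{\Gamma(\mu)}\int_0^1(1-r)^{\mu-1}r^{\sigma-1}e^{-\eps|y+\log r|}dr .
\]
The function $\log\varpi^2$ is $\eps$-Lipschitz, so $w$ is decreasing. Moreover,
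$\varpi^2\le Ce^{-\eps|y|}$, and $\varpi$ tends pointwise to a positive constant as
$\eps\to0$. In particular $\int w\,\E B'\,dp<\infty$.

Put $u=B-B_*$ and $v=F-F_*$. Then $BF-p=uF+vB_*$. Since $\E W=1$, we obtain
\begin{equation}\label{eq:en3}
\E\int_0^\infty w\,u'(uF)'\,dp+\E\int_0^\infty w\,u'(vB_*)'\,dp
=\E\int_0^\infty w\,u'(W-1)\,dp\le0 .
\end{equation}
The last integral converges absolutely by what we have just proved, and the second by
\eqref{eq:L2}. Hence so does the first.

\emph{Step 4: the cubic term.} Both $w$ and $F'$ are non-negative and non-increasing. Thus
\[
\int_{p_1}^{p_2}w\,u'(uF)'\,dp\ge\frac12\int_{p_1}^{p_2}wF'\,(u^2)'\,dp
\ge-\frac12(wF'u^2)(p_1).
\]
For $p_1\le1$ we have $(wF'u^2)(p_1)\le Cp_1^\eps\,(p_1^\sigma F')(p_1^{-\sigma}u)^2$. By
\eqref{eq:L2} this tends to zero in probability as $p_1\to0$. So the first integral in
\eqref{eq:en3} is almost surely non-negative, and therefore
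\begin{equation}\label{eq:quad}
\E\int_0^\infty w\,u'\,(p^\sigma v)'\,dp\le0 .
\end{equation}

\emph{Step 5: the quadratic term.} Let $y=\log p$ and $\alpha(y)=p^{1-\sigma}u'(p)$. By
\eqref{eq:L2}, $\|\alpha(y)\|+\|\partial_y\alpha(y)\|\le C$. From $v'=\mathcal Iu'$ and
$v(0)=0$ we get
\[
p^\sigma v'(p)=\frac1{\Gamma(\mu)}\int_1^\infty(r-1)^{\mu-1}r^{\sigma-1}
\alpha(y+\log r)\,dr,\qquad
p^{\sigma-1}v(p)=\int_0^1r^{-\sigma}\,(pr)^\sigma v'(pr)\,dr .
\]
Hence $(p^\sigma v)'=(k*\alpha)(y)$, for a function $k\ge0$ with
$\int e^{\sigma|y|/2}k(y)\,dy<\infty$. Inserting $\alpha=e^{i\xi y}$ gives its Fourier
transform,
\[
\hat k(\xi)=\frac{\Gamma(\sigma-i\xi)}{\Gamma(1-\sigma-i\xi)}\cdot
\frac{1+i\xi}{1-\sigma+i\xi}.
\]
By the reflection formula, the first factor is
$\pi^{-1}|\Gamma(\sigma+i\xi)|^2\sin\pi(\sigma+i\xi)$. Since $0<\sigma<1/2$, it follows that
\[
\operatorname{Re}\hat k(\xi)=\frac{|\Gamma(\sigma+i\xi)|^2}{\pi|1-\sigma+i\xi|^2}
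\Big[(1-\sigma+\xi^2)\sin\pi\sigma\cosh\pi\xi+\sigma\xi\cos\pi\sigma\sinh\pi\xi\Big]>0 .
\]
Inequality \eqref{eq:quad} reads $\E\int\varpi^2\alpha\,(k*\alpha)\,dy\le0$. Put
$\beta=\varpi\alpha$ and $e_\eps=\eps\,\E\int\beta^2dy$. Then $e_\eps\le C$, and also
$\eps\,\E\int(\partial_y\beta)^2dy\le C$. We have
$|\varpi(y)/\varpi(y')-1|\le C\eps\,e^{\sigma|y-y'|/2}$. Young's inequality and Plancherel's
identity therefore give
\begin{equation}\label{eq:coerc}
\E\int\operatorname{Re}\hat k\,|\hat\beta|^2\,d\xi\le Ce_\eps .
\end{equation}

\emph{Step 6: removal of the cut-off.} We estimate $\hat\beta$ on $\{|\xi|\le L\}$ by
\eqref{eq:coerc}, and on $\{|\xi|>L\}$ by the bound on $\partial_y\beta$. This gives
\[
e_\eps\le\frac{C\eps}{\min_{|\xi|\le L}\operatorname{Re}\hat k}+\frac C{L^2}.
\]
Hence $e_\eps\to0$ as $\eps\to0$. By \eqref{eq:coerc}, $\int\beta\chi\,dy\to0$ in $L^2(\PP)$
whenever $\hat\chi\in C_c^\infty(\R)$. By dominated convergence, $\int\alpha\chi\,dy=0$ almost
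surely for each such $\chi$. These functions are dense in $L^1(\R)$, and $\alpha$ is bounded and
continuous with values in $L^2(\PP)$. So $\alpha=0$. This means that $B'=B_*'$, and the
uniqueness of the Laplace transform gives $f=f_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KZ}]
Take any sequence $R\to\infty$ and any sequence of homogeneous stationary states. By
Theorems~\ref{thm:limit} and~\ref{thm:liou}, $(\mathbf f^R,\mathbf c^R)$ has a single limit
point, which is the deterministic pair in the statement. This proves convergence in
probability. By uniform integrability, the intensities of $\mathbf f^R$ converge as well. That
is,
\[
\rho_R^{-1}\PP(m_0/R\in dx)\to f_*(dx)\quad\text{vaguely on }(0,\infty).
\]
By \eqref{eq:upper}, $\limsup_R\rho_R^{-1}\PP(m_0>\Lambda R)\le C\Lambda^{-\sigma}$. Therefore
$\rho_R^{-1}\PP(m_0>R)\to f_*((1,\infty))=c_\mu/\sigma$.
\end{proof}

\end{document}
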